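\documentclass[a4paper,12pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Boundary Values of Eigenfunctions in \\ Variable Negative Curvature}
\author{Claude}
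\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a generic version of Helgason's conjecture for the universal cover of an arbitrary closed manifold of negative curvature. For all eigenvalues below the spectrum outside a discrete set, the Poisson transform formed with the Martin kernel is a topological isomorphism from a space of hyperfunctions on the sphere at infinity onto the space of all eigenfunctions. These hyperfunctions are dual to a quasi-analytic class of continuous functions, and they form a flabby sheaf. Distributions correspond to eigenfunctions of slow growth. The main step is a Holmgren type theorem: an eigenfunction which is negligible compared with the Green function along an open piece of the boundary vanishes identically.
\end{abstract}

\section{Introduction}

On a noncompact symmetric space of rank one every eigenfunction of the Laplacian is the Poisson integral of a hyperfunction on the sphere at infinity. This is Helgason's theorem \cite{Hel}. Its extension to higher rank, which he conjectured, was established in \cite{K6}. By \cite{Lew} and \cite{OS}, the eigenfunctions of slow growth are those whose boundary values are distributions. Hansen, Hilgert and Parthasarathy \cite{HHP} showed that, for generic spectral parameters, both results follow from the theory of Fuchsian equations of \cite{BG}.

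In variable negative curvature there is still a Poisson kernel. Anderson and Schoen \cite{AS} and Ancona \cite{An} proved that, below the spectrum, the Martin boundary is the sphere at infinity. So positive eigenfunctions are Poisson integrals of measures. Their theory does not cover eigenfunctions which are not linear combinations of positive ones. On trees these are represented by finitely additive measures \cite{Ca,PW}, but the proof uses that every edge disconnects the tree. For negatively curved manifolds it seems to have been unknown even whether the positive eigenfunctions span a dense subspace of the eigenspace.

The obstacle is the absence of a Fuchsian structure. On a symmetric space a solution which decays near a piece of the boundary has a convergent expansion there. The leading coefficient is an analytic function, and it determines the other coefficients by recursion. In variable curvature the leading coefficient still exists, as the limit of the quotient by the Green function. But it is only known to be H\"older continuous, and there is no recursion. Mazzeo \cite{Maz} and Vasy and Wunsch \cite{VW} proved unique continuation at infinity for solutions which decay faster than every exponential. The vanishing of the leading coefficient gives, a priori, only a small exponential gain over the Green function.

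In this paper we close this gap for the universal cover $X$ of any closed negatively curved manifold. We allow a periodic potential $V$, and we let $\lambda_0$ be the bottom of the spectrum of $-\Delta+V$ on $X$. Theorem~\ref{thm-unique} states that the leading coefficient on an arbitrarily small open subset of $\partial X$ determines a decaying solution, for all eigenvalues $\lambda<\lambda_0$ outside a set $Z$ which is finite or a sequence increasing to $\lambda_0$. No pinching or analyticity of the metric is assumed. For $\lambda\notin Z$ the leading coefficients therefore form a quasi-analytic sheaf on $\partial X$, which takes the place of the sheaf of analytic functions. Its global sections are the integrals of the Poisson kernel against functions in $C_c^\infty(X)$. In the symmetric case these are exactly the analytic functions; this is Schmid's dual form of Helgason's theorem, see \cite{GKKS}. Hyperfunctions are defined by duality, and Theorem~\ref{thm-poisson} gives the Poisson isomorphism, with supports, for hyperfunctions and also for distributions. In particular, every eigenfunction is a locally uniform limit of linear combinations of Poisson kernels with poles in a prescribed open subset of $\partial X$. We do not know whether $Z$ can be non-empty, so we cannot decide whether a prescribed value such as $\lambda=0$ lies outside $Z$. Nothing is claimed for $\lambda\geq\lambda_0$.

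The proof of the uniqueness theorem runs as follows. Restriction of decaying solutions to smaller and smaller half-spaces is described, modulo the deck group, by products of finitely many compact operators. These preserve the subspace of solutions with zero leading coefficient. If this subspace is not zero, a Carleman estimate (Appendix~\ref{app-carleman}) shows that their joint spectral radius on it is positive. The Berger--Wang formula for compact operators \cite{ST,Mo} then yields a Floquet solution along a closed geodesic which has zero leading coefficient. For very negative $\lambda$ such solutions are excluded by a frequency estimate of Almgren's type. Finally we continue in $\lambda$, much as for periodic operators on $\R^n$ \cite{Ku}. The multipliers of the unwanted Floquet solutions form an analytic set, and subharmonicity shows that it cannot contain a curve. The passage from uniqueness to the Poisson isomorphism follows the duality of Grothendieck \cite{Gr} and Martineau's construction of hyperfunctions \cite{Mar}.

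\section{Preliminaries}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq 2$ and negative sectional curvature. We scale the metric $g$ so that the curvature is $\leq-1$. Let $X$ be the universal cover, $\Gamma$ the deck group, and $o\in X$ a base point. The geodesic compactification $\bar X=X\cup\partial X$ is a closed ball; see \cite{BH} for its geometry. Let $V$ be a smooth real $\Gamma$-invariant function, and let $\lambda_0$ be the infimum of the spectrum of $-\Delta+V$ on $L^2(X)$. Put
\[ L_\lambda=-\Delta+V-\lambda,\qquad \cE_\lambda(X)=\{u\in C^\infty(X)\mid L_\lambda u=0\}. \]
If $\RE\lambda<\lambda_0$, then there is $c>0$ such that
\begin{equation}\label{eq-coercive}
c\|u\|_{H^1}^2\leq\RE\int_X\big(|\nabla u|^2+(V-\lambda)|u|^2\big),\qquad u\in H^1(X).
\end{equation}
Since $M$ is compact, Harnack's inequality and interior elliptic estimates hold uniformly on $X$. A solution on a connected open subset of $X$ which vanishes near a point vanishes identically.

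Open sets, neighbourhoods and closures are taken in $\bar X$, and $W'\Subset W$ means that the closure of $W'$ lies in $W$. A solution on an open set $W$ is a solution on $W\cap X$, and $\|v\|_W$ is the norm of $H^1(W):=H^1(W\cap X)$. If $A$ and $B$ are disjoint closed sets, then the distance from $x\in A\cap X$ to $B\cap X$ tends to infinity with $x$. In particular there is a \emph{cutoff}, that is, a smooth function with bounded derivatives, which equals $1$ near $A$ and $0$ near $B$. Interior estimates give
\begin{equation}\label{eq-caccioppoli}
\|v\|_{W'}\leq C\|v\|_{L^2(W)}\qquad\text{if $L_\lambda v=0$ on $W$ and $W'\Subset W$.}
\end{equation}

Let $\lambda<\lambda_0$, and let $G=G_\lambda>0$ be the kernel of $L_\lambda^{-1}$. Outside a ball about $x$, the function $G(x,\cdot)$ is in $H^1$, and it tends to zero at infinity. We use two theorems of Ancona \cite{An}. First, the Poisson (or Martin) kernel
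\[ K(x,\xi)=\lim_{y\to\xi}G(x,y)/G(o,y),\qquad \xi\in\partial X, \]
exists, is continuous, and is a positive solution in $x$. Second, for every $R$ there is $C$ such that
\begin{equation}\label{eq-ancona}
C^{-1}G(x,p)G(p,y)\leq G(x,y)\leq CG(x,p)G(p,y)
\end{equation}
if $x,y,p$ have mutual distances $\geq1$ and $p$ is within $R$ of the segment $[x,y]$. Put $G_o=\min(1,G(o,\cdot))\in L^2(X)$. All segments joining two disjoint closed sets $A$ and $B$ meet a fixed ball. So \eqref{eq-ancona} and Harnack's inequality give
\begin{equation}\label{eq-product}
G(x,y)\leq C_{A,B}\,G_o(x)G_o(y),\qquad x\in A\cap X,\ y\in B\cap X.
\end{equation}

Let $r$ be the distance from a point or from a complete geodesic. The gradient flow of $r$ identifies $\{r\geq1\}$ with $[1,\infty[\,\times\{r=1\}$. We write the volume as $J\,dr\,d\theta$, where $d\theta$ is the volume of $\{r=1\}$.

\begin{lemma}\label{lem-distance}
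On $\{r\geq1\}$ we have $\Hess r\geq\frac12(g-dr^2)$, and $\Hess r\geq g-dr^2$ in the case of a point. For $k\geq1$, the tensors $\nabla^kr$ and $\nabla^k\log J$ are bounded there by constants depending only on $M$ and $k$.
\end{lemma}
\begin{proof}
The lower and upper bounds for $\Hess r$ follow from the comparison theorem. For $1\leq r\leq2$ the other bounds follow from the compactness of $M$. Treat first $f=r$, starting from $k=3$, and then $f=\log J$, starting from $k=1$. The function $\langle\nabla r,\nabla f\rangle$ equals $1$ or $\Delta r$, respectively. Differentiate this identity $k$ times and commute derivatives. By induction on $k$,
\[ \nabla_{\nabla r}\nabla^kf+\sum\nolimits_{i=1}^k\nabla^kf(\ldots,S\,\cdot\,,\ldots)=O(1),\qquad S=\nabla\nabla r, \]
where $S$ acts on the $i$-th argument. The components of $\nabla^kf$ with a radial argument are bounded by the identity of order $k-1$. Along each normal geodesic, the remaining components satisfy a linear differential equation with damping at least $k/2$ and bounded source. So they are bounded too.
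\end{proof}

We need a family of half-spaces which is finite modulo $\Gamma$. Let $d_0$ be the diameter of $M$, and put $b=2d_0+4$. A \emph{cell} is a pair $p,q\in\Gamma o$ with $4\leq d(p,q)\leq2b$, together with the open set
\[ D(p,q)=\{x\in\bar X\mid d(x,p)-d(x,q)>0\}. \]
Here the difference of distances is extended continuously to $\bar X$. This set is star-shaped about $q$, hence connected. It meets $\partial X$, and its closure omits $p$ and a point of $\partial X$. An \emph{edge} is a pair of cells $D(p,q)$, $D(q,q')$ with $D(q,q')\Subset D(p,q)$. The group $\Gamma$ acts freely on cells and on edges, with finitely many orbits.

Let $c:\R\to X$ be a unit speed geodesic, and let $c(t(x))$ be the point of $c$ nearest to $x$. The function $t$ is $1$-Lipschitz and extends continuously to $\bar X\to[-\infty,\infty]$. Comparison with the hyperbolic plane gives
\[ 0\leq d(x,c)+|t(x)-u|-d(x,c(u))\leq2. \]
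Choose $p_k\in\Gamma o$ within $d_0$ of $c(kb)$, and put $D_k=D(p_k,p_{k+1})$ for $k\in\Z$. Then
\begin{equation}\label{eq-chain}
\{t\geq(k+1)b\}\subset D_k\subset\overline{D_k}\subset\{t>kb\}.
\end{equation}
So consecutive cells form edges. We call $(D_k)$ a \emph{chain} along $c$. The $D_k$ shrink to $c(\infty)$ as $k\to\infty$, and they exhaust $\bar X\setminus\{c(-\infty)\}$ as $k\to-\infty$. If $p_k$ is moved to $o$ by $\Gamma$, then the diameter of $D_{k+j}$ in $\bar X$ tends to zero as $j\to\infty$, uniformly in $k$ and $c$. For solutions $v$ on $D_k$,
\begin{equation}\label{eq-pointwise}
|v(x)|\leq C\|v\|_{D_k}\qquad\text{if $t(x)\geq(k+2)b$.}
\end{equation}

\section{Decaying eigenfunctions}

For $W$ open and $\RE\lambda<\lambda_0$ put
\[ H_\lambda(W)=\{v\in H^1(W)\mid L_\lambda v=0\}. \]
By \eqref{eq-coercive} and the Lax--Milgram lemma, $H^1(W)=H^1_0(W)\oplus H_\lambda(W)$, and the projections are holomorphic in $\lambda$. We use this to identify all the spaces $H_\lambda(W)$ with the fixed Hilbert space $Q(W)=H^1(W)/H_0^1(W)$. The restriction maps $H_\lambda(W)\to H_\lambda(W')$ then become holomorphic families of bounded operators $Q(W)\to Q(W')$.

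\begin{lemma}\label{lem-compact}
If $W'\Subset W$, then the restriction $H_\lambda(W)\to H_\lambda(W')$ is compact.
\end{lemma}
\begin{proof}
Let $\chi$ be a function of $d(\cdot,X\setminus W)$ with slope at most $1/R$, equal to $0$ where this distance is $\leq1$ and to $1$ where it is $\geq R+1$. Testing $L_\lambda v=0$ with $\chi^2\bar v$ and using \eqref{eq-coercive} gives
\[ c\|\chi v\|^2_{H^1}\leq\int|\nabla\chi|^2|v|^2\leq R^{-2}\|v\|_W^2. \]
The part of $W'\cap X$ where $\chi\neq1$ is relatively compact in $W\cap X$, and restriction to it is compact by interior regularity. Let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem-trace}
Let $\lambda<\lambda_0$ and $v\in H_\lambda(W)$. Then $v/G(o,\cdot)$ extends continuously to $W$. If $W'\Subset W$, then the extensions with $\|v\|_W\leq1$ are uniformly bounded and equicontinuous on $\overline{W'}$.
\end{lemma}
\begin{proof}
Choose a cutoff $\chi$ which is $1$ near $\overline{W'}$ and $0$ near $\bar X\setminus W$. Then $f=L_\lambda(\chi v)$ satisfies $\|f\|_{L^2}\leq C\|v\|_W$, and it is supported in a closed set $B$ disjoint from $\overline{W'}$. Since $\chi v\in H^1(X)$,
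\begin{equation}\label{eq-potential}
v(x)=\int G(x,y)f(y)\,dy,\qquad x\in W'\cap X.
\end{equation}
By \eqref{eq-product} and dominated convergence, $x\mapsto G(x,\cdot)/G(o,x)$ extends to a continuous map $\overline{W'}\to L^2(B\cap X)$, with value $K(\cdot,\xi)$ at $\xi\in\partial X$.
\end{proof}

We call the restriction of $v/G(o,\cdot)$ to $W\cap\partial X$ the \emph{trace} $\tau v$. This is the leading coefficient mentioned in the introduction. The proof shows that
\begin{equation}\label{eq-trace-potential}
\tau(L_\lambda^{-1}f)(\xi)=\int K(y,\xi)f(y)\,dy\qquad\text{if $f\in L^2(X)$ vanishes near $\xi$.}
\end{equation}
For $p\in X$ the boundary limit of $v/G(p,\cdot)$ is $\tau v/K(p,\cdot)$. Hence
\begin{equation}\label{eq-action}
\tau(v\circ\gamma^{-1})=K(\gamma o,\cdot)\,(\tau v)\circ\gamma^{-1},\qquad\gamma\in\Gamma.
\end{equation}

The trace is defined through positivity, but we shall need its kernel for complex $\lambda$. The following argument, a perturbation of a contraction along nested half-spaces, is related to the proof of analyticity of Martin kernels of random walks in \cite{Go}.

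\begin{proposition}\label{prop-holomorphic}
Every real $\lambda_*<\lambda_0$ is the centre of a disc in $\{\RE\lambda<\lambda_0\}$ with the following property. For every cell $D$ and every $\xi\in D\cap\partial X$ there is a holomorphic family, parametrized by the disc, of non-zero bounded functionals on $H_\lambda(D)$ whose kernel for real $\lambda$ is $\{v\mid\tau v(\xi)=0\}$.
\end{proposition}
\begin{proof}
Choose $\eta\in\partial X\setminus\bar D$ and a chain $(D_k)$ along the geodesic $c$ from $\eta$ to $\xi$. Until the disc has been chosen, constants are independent of $D,\xi,\eta$ and $k$.

We work first at $\lambda=\lambda_*$. Put $e=K(\cdot,\eta)$ and $e_k=e/e(p_k)$. By \eqref{eq-ancona}, $C^{-1}\leq e_k/G(p_k,\cdot)\leq C$ on $D_k$. As $|\nabla e|\leq Ce$, we get $\|e_k\|_{D_k}\leq C$. For $v\in H_{\lambda_*}(D_k)$ put $\ell_k(v)=\lim_{x\to\xi}v(x)/e_k(x)$. Move $p_k$ to $o$ and apply Lemma~\ref{lem-trace} to the finitely many possible edges $D_k\Supset D_{k+1}$. This gives $\|\ell_k\|\leq C$ and
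\[ |v-\ell_k(v)e_k|\leq\eps_j\|v\|_{D_k}\,e_k\quad\text{on $D_{k+j}$},\qquad\text{where $\eps_j\to0$ as $j\to\infty$.} \]
By \eqref{eq-caccioppoli} and Harnack's inequality it follows, with $m=j+1$, that
\[ \|v-\ell_k(v)e_k\|_{D_{k+m}}\leq C\eps_j\|v\|_{D_k}\,e(p_{k+m})/e(p_k). \]
Let $B_k(\lambda):Q(D_k)\to Q(D_{k+m})$ be the restriction map at $\lambda$ multiplied by $e(p_k)/e(p_{k+m})$. For fixed $m$ these factors are bounded, and there are finitely many restriction maps modulo $\Gamma$. Given $\eps>0$, we can therefore choose first $m$ and then a disc about $\lambda_*$, both independent of $D$ and $\xi$, such that on the disc
\begin{equation}\label{eq-rank-one}
\|B_k(\lambda)v-\ell_k(v)e_{k+m}\|\leq\eps\|v\|,\qquad v\in Q(D_k).
\end{equation}

Let $\mathcal L_k$ be the set of functionals $\ell$ on $Q(D_k)$ with $\ell(e_k)=1$ and $\|\ell-\ell_k\|\leq1$. If $\eps$ is small, then by \eqref{eq-rank-one} the map
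\[ \ell\mapsto\ell\circ B_k(\lambda)\big/\ell(B_k(\lambda)e_k) \]
sends $\mathcal L_{k+m}$ into the $C\eps$-neighbourhood of $\ell_k$ in $\mathcal L_k$, with Lipschitz constant $C\eps$. Fix $\eps$ so small that all the quantities $C\eps$ occurring here and below are $\leq1/4$. Iteration converges uniformly to functionals $\ell_{k,\lambda}\in\mathcal L_k$, $k\in m\Z$, which are holomorphic in $\lambda$ and satisfy
\[ \|\ell_{k,\lambda}-\ell_k\|\leq C\eps,\qquad
\ell_{k+m,\lambda}\circ B_k(\lambda)=a_k\,\ell_{k,\lambda},\qquad|a_k-1|\leq C\eps. \]
Thus $B_k(\lambda)$ maps $\ker\ell_{k,\lambda}$ into $\ker\ell_{k+m,\lambda}$, with norm $\leq C\eps\leq1/4$. On the other hand, the $i$-th iterate of a vector outside $\ker\ell_{k,\lambda}$ has norm at least a positive multiple of $(3/4)^i$.

Now let $\lambda$ be real, $v\in\ker\ell_{k,\lambda}$, and $w\in H_\lambda(D_k)\setminus\ker\ell_{k,\lambda}$. We have just seen that $\|v\|_{D_j}=o(\|w\|_{D_j})$ as $j\to\infty$ in $m\Z$. By \eqref{eq-caccioppoli}, Lemma~\ref{lem-trace} and \eqref{eq-ancona},
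\[ \|w\|_{D_j}\leq C_w\|G_\lambda(o,\cdot)\|_{L^2(D_{j-1})}\leq C'_w\,G_\lambda(o,p_j) \]
for large $j$. So \eqref{eq-pointwise} at $x=c((j+2)b)$ gives $\tau v(\xi)=0$. The functional $v\mapsto\tau v(\xi)$ does not vanish on $G_\lambda(p_k,\cdot)$. Hence its kernel equals $\ker\ell_{k,\lambda}$.

Finally choose $k\in m\Z$ with $D_k\subset D$, and compose $\ell_{k,\lambda}$ with the restriction from $D$. The result is not zero. Indeed $D\subset D_j$ for some $j\in m\Z$, $j<k$, and further composition with the restriction from $D_j$ gives a non-zero multiple of $\ell_{j,\lambda}$.
\end{proof}

Let $\Lambda$ be the union of these discs. It is a connected open subset of $\C$ containing $]-\infty,\lambda_0[$. On the intersection of two discs the two functionals attached to $(D,\xi)$ are proportional for real $\lambda$, hence for all $\lambda$. So for $\lambda\in\Lambda$ we may define $\cN_\lambda(D)\subset H_\lambda(D)$ as the intersection of their kernels over all $\xi\in D\cap\partial X$. For real $\lambda$ it is the kernel of $\tau$.

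\section{Floquet solutions}

Let $1\neq\gamma\in\Gamma$. It translates a geodesic $c$ by a length $l>0$, and its attracting and repelling fixed points are $\gamma^\pm=c(\pm\infty)$. Let $r$ be the distance from $c$ and $t$ the projection to $c$. Then $t\circ\gamma=t+l$, $\partial_rt=0$, and $|\nabla t|\leq1/\cosh r$. The quotient $\Sigma=\langle\gamma\rangle\backslash\{r=1\}$ is compact. On $\{r\geq1\}$ the metric is $dr^2+g_r$, and $\partial_rg_r\geq g_r$ by Lemma~\ref{lem-distance}. We denote by $\nabla_T$ the gradient along the level sets of $r$.

\begin{lemma}\label{lem-positive}
There are $s_0$ and $C$, independent of $\gamma$, such that for $\lambda=-s^2$, $s\geq s_0$, the equation $L_\lambda h=0$ has a positive $\gamma$-invariant solution on $\{r\geq1\}$ of the form
\[ h=e^{-sr}J^{-1/2}k,\qquad k|_{r=1}=1,\qquad|\nabla\log k|\leq C/s. \]
\end{lemma}
\begin{proof}
Put $h_0=e^{-sr}J^{-1/2}$ and $q=J^{1/2}\Delta J^{-1/2}-V$. By Lemma~\ref{lem-distance}, $q$ and $\nabla q$ are bounded independently of $\gamma$. Since $\partial_r\log J=\Delta r$, the equation $L_\lambda(h_0k)=0$ is the case $\vartheta=1$ of
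\begin{equation}\label{eq-k}
\Delta k+2\langle\nabla\log h_0,\nabla k\rangle+\vartheta qk=0,\qquad0\leq\vartheta\leq1.
\end{equation}
We solve \eqref{eq-k} on $[1,R]\times\Sigma$ with $k=1$ at $r=1$ and $\partial_rk=0$ at $r=R$. On functions of $r$ the operator is $\partial_r^2-2s\partial_r+\vartheta q$. Put $\delta=(1+\sup|q|)/s$ and assume $\delta\leq1$. Then $e^{\delta(r-1)}$ is a positive strict supersolution of the boundary problem, and $e^{-\delta(r-1)}$ is a subsolution. So there is a unique solution, it depends continuously on $\vartheta$ in $C^2$, and $\eta=\log k$ satisfies $|\eta|\leq\delta(r-1)$. In particular $|\nabla\eta|\leq\delta$ at $r=1$.

Let $a=\max|\nabla\eta|$, and suppose $\delta<a\leq1$. At $r=R$ we have $\partial_r|\nabla\eta|^2=-2\Hess r(\nabla\eta,\nabla\eta)\leq-|\nabla\eta|^2$. So the maximum is attained in the interior. The equation for $\eta$ is
\begin{equation}\label{eq-eta}
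\Delta\eta=2s\,\partial_r\eta+\langle\nabla\log J,\nabla\eta\rangle-|\nabla\eta|^2-\vartheta q.
\end{equation}
At the maximum point $\nabla|\nabla\eta|^2=0$, and Bochner's formula gives
\[ 0\geq\tfrac12\Delta|\nabla\eta|^2\geq|\Hess\eta|^2+2s\Hess r(\nabla\eta,\nabla\eta)-Ca. \]
Hence $|\nabla_T\eta|^2\leq Ca/s$ and $|\Delta\eta|\leq C$ at this point. By \eqref{eq-eta}, $|\partial_r\eta|\leq C/s$ there. Thus $a^2\leq Ca/s+C^2/s^2$.

We have shown that $a\leq1$ implies $a\leq C'/s$, with $C'$ independent of $\gamma$, $R$, $\vartheta$ and $s$. For $\vartheta=0$ we have $a=0$. If $s>C'$, continuity in $\vartheta$ gives $a\leq C'/s$ for $\vartheta=1$. Let $R\to\infty$ along a subsequence.
\end{proof}

\begin{proposition}\label{prop-large}
There is $\lambda_1<\lambda_0$ with the following property. Let $\lambda\leq\lambda_1$, $1\neq\gamma\in\Gamma$, and $\kappa\in\C^*$. Suppose that $\psi\in\cE_\lambda(X)$ satisfies $\psi\circ\gamma=\kappa\psi$, and that $\psi/G(o,\cdot)$ tends to zero at every point of $\partial X\setminus\{\gamma^\pm\}$. Then $\psi=0$.
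\end{proposition}
\begin{proof}
Put $\eps=1/100$ and $\lambda=-s^2$. Choose $\lambda_1$ so that $s\geq\max(1,s_0)$, $V+s^2>0$, and $2|\nabla\log k|\leq\eps$ in Lemma~\ref{lem-positive}. This choice does not depend on $\gamma$. From now on constants may depend on $s$, $\gamma$ and $\psi$, and $r$ is sufficiently large.

The maximum principle gives $G(c(0),\cdot)\leq Ch$. Therefore $w=\psi/h$ tends to zero as $r\to\infty$, uniformly for bounded $t$. By interior estimates $\nabla w$ is bounded for bounded $t$. Put $m=k^2|\kappa|^{-2t/l}$ and $\mu=\partial_r\log m$, so that $|\mu|\leq\eps$. For functions which transform under $\gamma$ like $w$, the products
\[ \langle u_1,u_2\rangle=\int_{\{r\}\times\Sigma}u_1\bar u_2\,m\,d\theta \]
are well defined, and we may integrate by parts on $\Sigma$. We have $\dive(h^2\nabla w)=0$, and $h^2$ times the volume is $e^{-2sr}k^2\,dr\,d\theta$. With a prime denoting $\partial_r$, the equation reads
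\[ w''=(2s-\mu)w'+Aw+f,\qquad Aw=-m^{-1}\dive_{d\theta}(m\nabla_Tw),\qquad|f|\leq Ce^{-r}|\nabla_Tw|. \]
The term $f$ arises from differentiating $|\kappa|^{-2t/l}$. Define
\[ N=\|w\|^2,\quad P=\|w'\|^2,\quad E=\|\nabla_Tw\|^2,\quad B=-\RE\langle w,w'\rangle,\quad F=E-P. \]
These functions of $r$ are $O(e^{\eps r})$. Since $\partial_rg_r\geq g_r$,
\begin{align*}
E'&\leq-(1-\eps)E+2\RE\langle Aw,w'\rangle,\\
P'&\geq(4s-\eps)P+2\RE\langle Aw,w'\rangle-Ce^{-r}\sqrt{EP}.
\end{align*}
Differentiating also $N$ and $B$, we obtain
\begin{gather}
F'\leq-(1-2\eps)E-(4s-2\eps)P,\qquad|N'+2B|\leq\eps N,\label{eq-F}\\
B'=2sB-E-P+\varrho,\qquad|\varrho|\leq Ce^{-r}\sqrt{NE}.\label{eq-B}
\end{gather}
In particular,
\begin{equation}\label{eq-B2}
B'\leq2sB-P+Ce^{-2r}N.
\end{equation}

We first show that $e^{-2\eps r}N$ is non-increasing. Put $\tilde N(r)=\int_r^\infty e^{-2s(u-r)}N(u)\,du$. Integrating \eqref{eq-B2} from infinity gives $B\geq-Ce^{-2r}\tilde N$, hence $N'\leq\eps N+Ce^{-2r}\tilde N$. The function $e^{-2\eps r}N$ tends to zero. If it increased somewhere, it would attain its maximum over a half-line at an interior point. There $N'=2\eps N>0$ and $\tilde N\leq N$, which is impossible for large $r$. Consequently
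\begin{equation}\label{eq-B-lower}
\tilde N\leq N,\qquad B\geq-Ce^{-2r}N.
\end{equation}
If $N$ vanishes at one large $r$, it vanishes from there on, and $\psi=0$ by unique continuation. Assume therefore that $N>0$.

Next we show that the frequency $U=B/N$ decays exponentially. By \eqref{eq-F}, $F'\leq(4s-2\eps)F$. Integration from infinity gives $F\geq0$, that is, $P\leq E$. Put $\Theta=F-(2s+\frac18)B$. By \eqref{eq-F} and \eqref{eq-B},
\[ \Theta'-2s\Theta\leq-(\tfrac78-2\eps)E+(\tfrac18+2\eps)P+C|\varrho|\leq-\tfrac12E+C|\varrho|\leq Ce^{-2r}N. \]
Integrating from infinity and using \eqref{eq-B-lower}, we find $C_1$ such that $\Theta_1=\Theta+C_1e^{-2r}N\geq0$. Also $P_1=P-B^2/N\geq0$. As $E=\Theta+(2s+\frac18)B+P_1+B^2/N$, we have
\[ |\varrho|\leq Ce^{-r}\Big(\sqrt{N(\Theta_1+P_1)}+\sqrt{N|B|}+|B|\Big)\leq\Theta_1+P_1+\eps|B|+Ce^{-2r}N. \]
Equation \eqref{eq-B} says $B'=-\Theta-\frac18B-2P+\varrho$. Therefore
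\[ NU'=B'-UN'\leq-\Theta-2P_1-\tfrac18B+\eps|B|+\varrho\leq-\tfrac18B+2\eps|B|+Ce^{-2r}N. \]
By \eqref{eq-B-lower} this gives $U'\leq-(\frac18-2\eps)U+Ce^{-2r}$, and hence $|U|\leq Ce^{-r/10}$.

Integrating \eqref{eq-B2} now yields $\int_r^{r+1}P\leq Ce^{-r/10}N(r)$. Since $w$ tends to zero, $w(r)=-\int_r^\infty w'$. Using $|\mu|\leq\eps$ and $N(r+j)\leq e^{2\eps j}N(r)$ we obtain
\[ \sqrt{N(r)}\leq\int_r^\infty e^{\eps(u-r)/2}\sqrt{P(u)}\,du
\leq C\sum_{j\geq0}e^{3\eps j/2}e^{-(r+j)/20}\sqrt{N(r)}\leq Ce^{-r/20}\sqrt{N(r)}. \]
For large $r$ this is a contradiction.
\end{proof}

Let $D$ be a cell and let $\gamma\in\Gamma$ satisfy $\gamma D\Subset D$. By Lemma~\ref{lem-compact}, $T_\lambda v=(v\circ\gamma)|_D$ defines a holomorphic family of compact operators on $H_\lambda(D)=Q(D)$. Put
\[ Y(D,\gamma)=\{(\lambda,\kappa)\in\Lambda\times\C^*\mid T_\lambda v=\kappa v\ \text{for some}\ 0\neq v\in\cN_\lambda(D)\}. \]

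\begin{proposition}\label{prop-discrete}
The set $Y=Y(D,\gamma)$ is closed and discrete in $\Lambda\times\C^*$. It contains no point with $\lambda\in\,]-\infty,\lambda_1]$.
\end{proposition}
\begin{proof}
From $\gamma D\Subset D$ we get $\gamma\neq1$ and $\gamma^+\in D$. So the sets $\gamma^{-j}D$ increase and cover $\bar X\setminus\{\gamma^-\}$. If $T_\lambda v=\kappa v$, then $\psi=\kappa^{-j}v\circ\gamma^j$ on $\gamma^{-j}D$ defines $\psi\in\cE_\lambda(X)$ with $\psi\circ\gamma=\kappa\psi$. If $\lambda$ is real and $\tau v=0$, then by \eqref{eq-action} the trace of $\psi$ vanishes off $\gamma^-$. So the second assertion follows from Proposition~\ref{prop-large}.

The set $Y$ is analytic. Indeed, let $\kappa'\neq0$ be an eigenvalue of $T_{\lambda'}$. For $(\lambda,\kappa)$ near $(\lambda',\kappa')$, the kernel of $T_\lambda-\kappa$ lies in the range of the Riesz projection of $T_\lambda$ for a small circle about $\kappa'$. This range has a finite basis which is holomorphic in $\lambda$. In this basis the conditions $T_\lambda v=\kappa v$ and $v\in\cN_\lambda(D)$ are linear equations whose coefficients are holomorphic on one neighbourhood, by Proposition~\ref{prop-holomorphic}. So $Y$ is locally the common zero set of the maximal minors of this system.

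The fibres of $Y$ over $\Lambda$ are discrete in $\C^*$ and locally uniformly bounded. Let $Y_1$ be the union of the one-dimensional components of $Y$, and put
\[ u(\lambda)=\log\max\{|\kappa|\mid(\lambda,\kappa)\in Y_1\}, \]
with $u(\lambda)=-\infty$ if the fibre is empty. Given $\lambda'$, there are arbitrarily small $a>0$ such that $T_{\lambda'}$ has no eigenvalue of modulus $a$. Over a neighbourhood of $\lambda'$, the part of $Y_1$ with $|\kappa|>a$ is then empty or a finite branched covering. It is the zero set of a monic polynomial in $\kappa$ with holomorphic coefficients, so $\max(u,\log a)$ is subharmonic there. It follows that $\max(u,\log a)$ is subharmonic on $\Lambda$ for every $a>0$. Letting $a\to0$ we see that $u$ is subharmonic or identically $-\infty$. But $u=-\infty$ on $]-\infty,\lambda_1]$, which is not a polar set. Hence $Y_1$ is empty, and $Y$ is discrete.
\end{proof}

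\section{Uniqueness at infinity}

Call $\lambda<\lambda_0$ \emph{exceptional} if there are a connected open set $W$ meeting $\partial X$ and a function $0\neq v\in H_\lambda(W)$ with $\tau v=0$. Let $Z$ be the set of exceptional parameters.

\begin{theorem}\label{thm-unique}
The set $Z$ is contained in $]\lambda_1,\lambda_0[$ and has no accumulation point other than possibly $\lambda_0$. Let $\lambda<\lambda_0$, $\lambda\notin Z$, and let $W\subset\bar X$ be a connected open set meeting $\partial X$. If $L_\lambda v=0$ on $W\cap X$ and
\[ \lim_{x\to\xi}v(x)/G(o,x)=0\qquad\text{for all $\xi\in W\cap\partial X$,} \]
then $v=0$.
\end{theorem}

For a finite set of bounded operators on a Banach space, let $a_j$ be the largest norm of a product of $j$ of them. Their joint spectral radius is $\lim a_j^{1/j}=\inf a_j^{1/j}$. If the operators are compact, then the Berger--Wang formula of Shulman and Turovski\u{\i} \cite{ST}, see also \cite[Theorem~1.3]{Mo}, says that it equals $\limsup r_j^{1/j}$, where $r_j$ is the largest spectral radius of a product of $j$ factors. We need only this consequence: if the joint spectral radius is positive, then some product has a non-zero eigenvalue.

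\begin{proof}[Proof of Theorem~\ref{thm-unique}]
A function $v$ as in the last assertion is $O(G(o,\cdot))$ near a boundary point. By \eqref{eq-caccioppoli} it is in $H^1$ on a smaller connected neighbourhood. So that assertion follows from the definition of $Z$ and unique continuation. We prove the assertions about $Z$.

Choose representatives $D^i$ of the $\Gamma$-orbits of cells, and put $Q=\bigoplus_iQ(D^i)$. To an edge $e$ of the form $D^i\Supset\gamma D^j$ attach the operator $A_e(\lambda)$ on $Q$ which maps $v\in H_\lambda(D^i)$ to $v\circ\gamma\in H_\lambda(D^j)$ and is zero on the other summands. These finitely many operators are compact and holomorphic in $\lambda$. For real $\lambda$ they preserve the closed subspace $\cN_\lambda=\bigoplus_i\cN_\lambda(D^i)$, by \eqref{eq-action}. Let $\rho(\lambda)$ be their joint spectral radius on $\cN_\lambda$.

Let $I\subset\,]-\infty,\lambda_0[$ be a compact interval, and let $N$ be the constant of Proposition~\ref{prop-carleman} for $I$. We claim that
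\begin{equation}\label{eq-jsr}
\rho(\lambda)\geq\rho_0:=e^{-Nb},\qquad\lambda\in Z\cap I.
\end{equation}
Take $v$ and $W$ as in the definition of $Z$, and $\xi\in W\cap\partial X$. For $x\in X\setminus\{o\}$ let $(D_k)$ be a chain along the geodesic $c$ with $c(0)=o$ and $c(d(o,x))=x$. There is $k_0$ such that $D_{k_0}\subset W$ for all $x$ in a neighbourhood of $\xi$. Modulo $\Gamma$, the restriction from $D_{k_0}$ to $D_k$ is a product of $k-k_0$ operators $A_e(\lambda)$. If $\rho(\lambda)<\rho_0$, we therefore have $\|v\|_{D_k}\leq C\rho_0^k$, uniformly in $x$. By \eqref{eq-pointwise}, $|v(x)|\leq Ce^{-Nd(o,x)}$ near $\xi$. Proposition~\ref{prop-carleman} gives $v=0$, a contradiction. This proves \eqref{eq-jsr}.

Now let $\lambda_{(n)}\in Z\cap I$ be a sequence, possibly constant, which converges to $\lambda_*$. Fix a free ultrafilter $\cU$ on the indices. Then
\[ \cN_*=\{v\in Q\mid\lim\nolimits_\cU\operatorname{dist}(v,\cN_{\lambda_{(n)}})=0\} \]
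is a closed subspace invariant under the $A_e(\lambda_*)$. For a word $\omega$ in the edges let $A_\omega$ be the corresponding product. Fix $j$. By \eqref{eq-jsr}, for each $n$ there are a unit vector $v_n\in\cN_{\lambda_{(n)}}$, an edge $e$, and a word $\omega$ of length $j$ such that
\[ \|A_\omega(\lambda_{(n)})A_e(\lambda_{(n)})v_n\|\geq\rho_0^{j+1}/2. \]
The same $e$ and $\omega$ serve for $\cU$-almost all $n$. Since $A_e(\lambda_*)$ is compact, $A_e(\lambda_{(n)})v_n$ converges in norm along $\cU$. The limit lies in $\cN_*$, and its norm is bounded independently of $j$. So the joint spectral radius of the $A_e(\lambda_*)$ on $\cN_*$ is at least $\rho_0$.

By the Berger--Wang formula there are a word $\omega$, a number $\kappa\neq0$, and $0\neq v\in\cN_*$ with $A_\omega(\lambda_*)v=\kappa v$. As $A_\omega(\lambda_*)$ is not nilpotent, $\omega$ is a path of edges from some $D=D^i$ to a translate $\gamma D\Subset D$. Thus $A_\omega(\lambda)$ equals $T_\lambda$ on $Q(D)$ and zero on the other summands. Choose a small closed disc about $\kappa$ which contains neither $0$ nor another eigenvalue of $A_\omega(\lambda_*)$. For large $n$, let $\Pi_n$ be the Riesz projection of $A_\omega(\lambda_{(n)})$ for this disc. It preserves $\cN_{\lambda_{(n)}}$, because the resolvent set of a compact operator is connected. Choose $v'_n\in\cN_{\lambda_{(n)}}$ tending to $v$ along $\cU$. Then $\Pi_nv'_n\to v\neq0$. So for $\cU$-almost all $n$ there is $\kappa_n$ in the disc such that
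\[ (\lambda_{(n)},\kappa_n)\in Y(D,\gamma). \]
By Proposition~\ref{prop-discrete} these points form a finite set. Hence the $\lambda_{(n)}$ cannot be pairwise distinct, and $Z\cap I$ is finite. Applied to a constant sequence, the same proposition gives $\lambda>\lambda_1$ for every $\lambda\in Z$.
\end{proof}

\section{Boundary values}

From now on we fix $\lambda<\lambda_0$, $\lambda\notin Z$. Let $\cA=\cA_\lambda$ be the sheaf of continuous functions on $\partial X$ which are locally of the form $\tau v$, $v\in H_\lambda(W)$. The group $\Gamma$ acts on it by \eqref{eq-action}. For compact $S\subset\partial X$, let $\cA(S)$ be the space of germs of sections along $S$. For a function $f$ on $X$ put
\[ \hat f(\xi)=\int_Xf(x)K(x,\xi)\,dx. \]

\begin{lemma}\label{lem-test}
The trace is a bijection $\varinjlim_{W\supset S}H_\lambda(W)\to\cA(S)$, and this makes $\cA(S)$ a (DFS)-space. The sheaf $\cA$ is quasi-analytic: a section over a connected open set which vanishes near a point is zero. Moreover, $\cA(\partial X)=\{\hat f\mid f\in C_c^\infty(X)\}$.
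\end{lemma}
\begin{proof}
Consider the sheaf on $\bar X$ of solutions which are in $H^1$ near each point. By Theorem~\ref{thm-unique}, $\tau$ maps its restriction to $\partial X$ isomorphically onto $\cA$. Sections over a compact set extend to a neighbourhood, which gives the bijection. The limit can be taken over a sequence $W_{j+1}\Subset W_j$ of neighbourhoods all of whose components meet $S$. The restriction maps are then injective, and compact by Lemma~\ref{lem-compact}. So the limit is a (DFS)-space. If $W$ is connected and $\tau v$ vanishes near one point of $W\cap\partial X$, then $v=0$ by Theorem~\ref{thm-unique} and unique continuation. Hence the set where the germ of a section vanishes is open and closed. The last assertion follows from \eqref{eq-potential} and \eqref{eq-trace-potential}.
\end{proof}

We refer to \cite{Ko} for (DFS)-spaces. The strong dual $\cA'(S)$ is a Fr\'echet space, and its dual is $\cA(S)$. We call the elements of $\cA'(\partial X)$ \emph{hyperfunctions}.

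Let $\cE_\lambda(X;S)$ be the space of those $u\in\cE_\lambda(X)$ which are $O(G(o,\cdot))$ near every point of $\partial X\setminus S$. By \eqref{eq-caccioppoli} and Lemma~\ref{lem-trace} it is equivalent to require $\|u\|_W<\infty$ for all $W\Subset\bar X\setminus S$. These seminorms make $\cE_\lambda(X;S)$ a Fr\'echet space, and $\cE_\lambda(X;\partial X)=\cE_\lambda(X)$.

\begin{proposition}\label{prop-bv}
Let $u\in\cE_\lambda(X;S)$. There is a unique $\beta_\lambda u\in\cA'(S)$ such that
\begin{equation}\label{eq-bv}
\langle\beta_\lambda u,\tau v\rangle=\int_Xu\,L_\lambda(\chi v)
\end{equation}
whenever $W\supset S$, $v\in H_\lambda(W)$, and $\chi$ is a cutoff equal to $1$ near $S$ and to $0$ near $\bar X\setminus W$.
\end{proposition}
\begin{proof}
The function $L_\lambda(\chi v)$ is in $L^2$ and vanishes near $S$. So the integral converges, and it is bounded by $C\|v\|_W$. Suppose that $v_1$ and $v_2$ have the same trace near $S$. By Lemma~\ref{lem-test}, $w=\chi_1v_1-\chi_2v_2$ vanishes near $S$. Choose a cutoff $\chi'$ which vanishes near $S$ and equals $1$ near the closure of $\supp w$. Both $w$ and $\chi'u$ are in the domain of the self-adjoint operator $L_\lambda$. Hence
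\[ \int u\,L_\lambda w=\int\chi'u\,L_\lambda w=\int L_\lambda(\chi'u)\,w=0. \]
So the right-hand side of \eqref{eq-bv} depends only on the germ of $\tau v$.
\end{proof}

We call $\beta_\lambda u$ the \emph{boundary value} of $u$.

To treat slow growth, let $\cS(X)$ be the Fr\'echet--Schwartz space of smooth functions $f$ such that $e^{Nd(o,\cdot)}|\nabla^kf|$ is bounded for all $N$ and $k$. By Harnack's inequality, $|\log K(x,\xi)|\leq C(1+d(o,x))$. So $f\mapsto\hat f$ is continuous from $\cS(X)$ to $C(\partial X)$. Let $\cC(\partial X)$ be its image, with the quotient topology. By Lemma~\ref{lem-test} and \eqref{eq-potential}, $\cA(\partial X)$ is continuously and densely embedded in $\cC(\partial X)$. We call the elements of the dual $\cC'(\partial X)\subset\cA'(\partial X)$ \emph{distributions}. For a symmetric space and $V=0$, $\cC(\partial X)=C^\infty(\partial X)$; this is the dual form of the theorem of \cite{Lew}.

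\begin{proposition}\label{prop-kernel}
If $f\in\cS(X)$, then $\hat f=0$ if and only if $f\in L_\lambda\cS(X)$.
\end{proposition}
\begin{proof}
One implication is an integration by parts. For the other, we first claim that for every $\delta>0$ there is $C_\delta$ such that for all edges $D=D(p,q)\Supset D'$,
\begin{equation}\label{eq-interpolation}
\|w\|_{D'}\leq\delta\|w\|_D+C_\delta\sup\nolimits_{D'\cap\partial X}|\tau w|/K(p,\cdot),\qquad w\in H_\lambda(D).
\end{equation}
By $\Gamma$-invariance it suffices to consider one edge. If the claim failed, there would be unit vectors $w_j$ with $\|w_j\|_{D'}\geq\delta$ and $\tau w_j\to0$ on $D'\cap\partial X$. By Lemmas~\ref{lem-compact} and \ref{lem-trace}, a weak limit would be non-zero on $D'$ and have zero trace there. This contradicts $\lambda\notin Z$.

Let $\hat f=0$ and $v=L_\lambda^{-1}f\in H^1(X)$. Let $(D_k)$ be a chain along a geodesic with $c(0)=o$. The following estimates hold for $k\geq0$ and every $N$, uniformly in $c$. Let $f_k$ be the product of $f$ with the indicator function of $D_k$, and put $w_k=L_\lambda^{-1}(f-f_k)$. Then $w_k\in H_\lambda(D_k)$. Since $d(o,\cdot)\geq kb$ on $D_k$, we have $\|v-w_k\|_{H^1}\leq C\|f_k\|_{L^2}=O(e^{-Nk})$. By \eqref{eq-trace-potential}, $\tau w_k=-\hat f_k$ on $D_k\cap\partial X$. Hence $\tau w_k/K(p_k,\cdot)=O(e^{-Nk})$ there. Applying \eqref{eq-interpolation} to $w_k$ gives
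\[ \|v\|_{D_{k+1}}\leq\delta\|v\|_{D_k}+C_{\delta,N}\,e^{-Nk}. \]
With $\delta<e^{-N}$ it follows that $\|v\|_{D_k}=O(e^{-Nk})$. As $c$ and $N$ are arbitrary, \eqref{eq-chain} and interior estimates show that $v\in\cS(X)$.
\end{proof}

\section{The Poisson isomorphism}

For $x\in X$ the function $K(x,\cdot)$ is the trace of $G(x,\cdot)$, so it belongs to $\cA(\partial X)$. The \emph{Poisson transform} of $\nu\in\cA'(S)$ is
\[ (\cP_\lambda\nu)(x)=\langle\nu,K(x,\cdot)\rangle. \]
For a measure $\nu$ this is the usual Martin integral. Let $\cE^*_\lambda(X)$ be the space of eigenfunctions of slow growth, that is, with $|u|\leq Ce^{Nd(o,\cdot)}$ for some $C$ and $N$. By interior estimates it is the kernel of $L_\lambda$ in the strong dual $\cS'(X)$, and we give it the induced topology.

\begin{theorem}\label{thm-poisson}
Let $X$ be the universal cover of a closed manifold of negative curvature. Let $\lambda<\lambda_0$ lie outside the discrete set $Z$ of Theorem~\ref{thm-unique}.
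\begin{enumerate}
\item[(i)] The Poisson transform $\cP_\lambda:\cA'(\partial X)\to\cE_\lambda(X)$ is a $\Gamma$-equivariant topological isomorphism with inverse $\beta_\lambda$. For every compact $S\subset\partial X$, it is a topological isomorphism $\cA'(S)\to\cE_\lambda(X;S)$.
\item[(ii)] The spaces $\cB(U)=\cA'(\partial X)/\cA'(\partial X\setminus U)$ form a flabby sheaf on $\partial X$. The boundary value of $u\in\cE_\lambda(X)$ vanishes on an open set $U$ if and only if $u=O(G(o,\cdot))$ near every point of $U$.
\item[(iii)] The restriction $\cP_\lambda:\cC'(\partial X)\to\cE^*_\lambda(X)$ is a topological isomorphism.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Locally in $x$, the map $x\mapsto G(x,\cdot)$ is smooth with values in $H_\lambda(W)$ for a small neighbourhood $W$ of $S$, and it is annihilated by $L_\lambda$. So $\cP_\lambda\nu\in\cE_\lambda(X)$ for $\nu\in\cA'(S)$. If $S\subset W''\Subset W'$, then \eqref{eq-caccioppoli} and \eqref{eq-product} give
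\begin{equation}\label{eq-kernel-bound}
\|G(x,\cdot)\|_{W''}\leq CG_o(x),\qquad x\in X\setminus W'.
\end{equation}
Hence $\cP_\lambda\nu\in\cE_\lambda(X;S)$. Continuity follows from the closed graph theorem. Equivariance holds because $\gamma$ maps $K(x,\cdot)$ to $K(\gamma x,\cdot)$ under the action \eqref{eq-action}.

Let $v$ and $\chi$ be as in \eqref{eq-bv}, with $\chi=1$ on $W'\supset S$, and put $f=L_\lambda(\chi v)$. By \eqref{eq-kernel-bound}, the representation $v=\int f(x)G(x,\cdot)\,dx$ of \eqref{eq-potential} converges as a Bochner integral in $H_\lambda(W'')$. Therefore
\begin{equation}\label{eq-fubini}
\langle\nu,\tau v\rangle=\int f\,\cP_\lambda\nu=\langle\beta_\lambda\cP_\lambda\nu,\tau v\rangle,
\end{equation}
so $\beta_\lambda\cP_\lambda$ is the identity. Conversely, let $u\in\cE_\lambda(X;S)$ and $x\in X$. In \eqref{eq-bv} take $v=G(x,\cdot)$ and $\chi=1-\zeta$, where $\zeta\in C_c^\infty(X)$ equals $1$ near $x$. Then $L_\lambda(\chi v)=\delta_x-L_\lambda(\zeta v)$, and $\zeta v$ has compact support. Hence $(\cP_\lambda\beta_\lambda u)(x)=u(x)$. The open mapping theorem completes the proof of (i).

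(ii) By (i), the natural maps $\cA'(S)\to\cA'(\partial X)$ are injective. The condition defining $\cE_\lambda(X;S)$ is local, so
\begin{equation}\label{eq-intersection}
\cA'\big(\textstyle\bigcap_iS_i\big)=\bigcap_i\cA'(S_i)
\end{equation}
for every family of compact sets. The map $\cA(S_1\cup S_2)\to\cA(S_1)\oplus\cA(S_2)$ is injective. Its image is closed, being the kernel of the difference of the restrictions to $S_1\cap S_2$. For (DFS)-spaces this makes it a topological embedding, and the Hahn--Banach theorem gives
\begin{equation}\label{eq-sum}
\cA'(S_1\cup S_2)=\cA'(S_1)+\cA'(S_2).
\end{equation}
By \eqref{eq-intersection}, a section of $\cB$ which vanishes locally is zero. By \eqref{eq-sum}, compatible sections over finitely many open sets can be glued. This settles coverings of $\partial X$.

Consider compatible sections on an open covering of $U\neq\partial X$. Put $S=\partial X\setminus U$, and let $S_j$ be the closed $1/j$-neighbourhood of $S$ for a round metric on $\partial X$. Every component of $S_j$ meets $S$. By quasi-analyticity $\cA(S_j)\to\cA(S)$ is injective, so $\cA'(S)$ is dense in $\cA'(S_j)$. Finite gluing gives $\nu_j\in\cA'(\partial X)$ which represent the given sections on $\partial X\setminus S_j$. Then $\nu_{j+1}-\nu_j\in\cA'(S_j)$. Modifying the $\nu_j$ successively by elements of $\cA'(S)$, we can arrange that $\sum_{j\geq i}(\nu_{j+1}-\nu_j)$ converges in $\cA'(S_i)$ for every $i$. The limit of the $\nu_j$ then represents the given sections on $U$. So $\cB$ is a sheaf. It is flabby by definition, and the assertion on vanishing follows from (i).

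(iii) By Proposition~\ref{prop-kernel}, $\cC(\partial X)=\cS(X)/L_\lambda\cS(X)$. Since $\cS(X)$ is a Fr\'echet--Schwartz space, the transpose of $f\mapsto\hat f$ is a topological isomorphism from $\cC'(\partial X)$ onto the annihilator of $L_\lambda\cS(X)$, which is $\cE_\lambda^*(X)$. As in \eqref{eq-fubini}, $\langle\nu,\hat f\rangle=\int f\,\cP_\lambda\nu$ for $f\in C_c^\infty(X)$. So this transpose is $\cP_\lambda$.
\end{proof}

\begin{corollary}
Let $\lambda<\lambda_0$, $\lambda\notin Z$, and let $U\subset\partial X$ be open and non-empty. Then the functions $K(\cdot,\xi)$, $\xi\in U$, span a dense subspace of $\cE_\lambda(X)$. In particular, so do the positive eigenfunctions.
\end{corollary}
\begin{proof}
An element of $\cA(\partial X)$ which vanishes on $U$ is zero, by Lemma~\ref{lem-test}. So the Dirac measures $\delta_\xi$, $\xi\in U$, span a dense subspace of $\cA'(\partial X)$. Apply $\cP_\lambda$.
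\end{proof}

\appendix

\section{A Carleman estimate}\label{app-carleman}

The following result is a variant of those in \cite{Maz,VW}, and like them it rests on convexity. We give the proof because we need a version which is local at the boundary and in which a fixed exponential rate suffices.

\begin{proposition}\label{prop-carleman}
For every bounded interval $I\subset\R$ there is $N$ with the following property. Let $\lambda\in I$, let $W$ be a connected open neighbourhood of $\xi\in\partial X$, and let $L_\lambda v=0$ on $W$. If $|v|\leq Ce^{-Nd(o,\cdot)}$ near $\xi$, then $v=0$.
\end{proposition}
\begin{proof}
We may assume that $v$ is real. Choose a truncated cone with vertex $o$ which is a neighbourhood of $\xi$ in $W$ and on which the bound holds. Its complement in $X$ is star-shaped about $o$. Let $\Omega$ be the closed $1$-neighbourhood of this complement. Then $\Omega$ is quasiconvex with a universal constant, and $d(x,\Omega)\to\infty$ as $x\to\xi$. Fix $\alpha$ with $\sup_y\int_Xe^{-\alpha d(x,y)}\,dx<\infty$. For $d(x,\Omega)>1$ put
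\[ \varphi(x)=-\alpha^{-1}\log\int_\Omega e^{-\alpha d(x,y)}\,dy. \]
Let $y_0\in\Omega$ be nearest to $x$. By quasiconvexity every segment $[x,y]$, $y\in\Omega$, passes within a universal distance of $y_0$. Hence $d(x,y)\geq d(x,y_0)+d(y_0,y)-C$, and the gradients at $x$ of the functions $d_y=d(\cdot,y)$ differ from each other by $O(e^{-d(x,\Omega)})$. As $y_0$ lies in a closed unit ball contained in $\Omega$, we get $|\varphi-d(\cdot,\Omega)|\leq C$. With respect to the probability measure on $\Omega$ proportional to $e^{-\alpha d(x,y)}dy$, the gradient $\nabla\varphi$ is the mean of $\nabla d_y$, and $\Hess\varphi$ is the mean of $\Hess d_y$ minus $\alpha$ times the covariance of $\nabla d_y$. Higher derivatives of $\varphi$ are likewise polynomials in means of products of derivatives of $d_y$. By Lemma~\ref{lem-distance}, the derivatives of $\varphi$ of orders one to four are bounded independently of $\Omega$. Put $\eps=1/10$. After subtracting a large constant from $\varphi$, we have on $U=\{\varphi>0\}$
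\[ d(\cdot,\Omega)\geq2,\qquad1-\eps\leq|\nabla\varphi|\leq1,\qquad\Hess\varphi\geq(1-\eps)g-d\varphi^2. \]

Let $\Phi=h(\varphi)$ and $\sigma=h'(\varphi)$, where $h'\geq\sigma_0$ and $|h^{(j)}|\leq\eps h'$ for $j=2,3,4$. Then $e^\Phi\Delta e^{-\Phi}=S+A$, with $S=\Delta+|\nabla\Phi|^2$ symmetric and $A=-2\nabla_{\nabla\Phi}-\Delta\Phi$ antisymmetric. For real $w\in C_c^\infty(U)$, integration by parts gives
\begin{multline*}
\|(S+A)w\|^2=\|Sw\|^2+\|Aw\|^2\\
+\int\Big(4\Hess\Phi(\nabla w,\nabla w)+4\Hess\Phi(\nabla\Phi,\nabla\Phi)w^2-(\Delta^2\Phi)w^2\Big).
\end{multline*}
Here $\Hess\Phi\geq\sigma\big((1-\eps)g-(1+\eps)d\varphi^2\big)$. In particular $\Hess\Phi(\nabla\Phi,\nabla\Phi)\geq-2\eps\sigma^3$. The functions $\Delta\Phi$, $\Delta^2\Phi$ and $\Delta\sigma$ are $O(\sigma)$. Furthermore,
\begin{gather*}
\sigma\langle\nabla\varphi,\nabla w\rangle^2\leq\sigma^{-1}(Aw)^2+C\sigma w^2,\\
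\int\sigma|\nabla w|^2=\int\big(\sigma|\nabla\Phi|^2+\tfrac12\Delta\sigma\big)w^2-\int\sigma w\,Sw
\geq\int\big((1-\eps)^2\sigma^3-C\sigma^2\big)w^2-\tfrac14\|Sw\|^2.
\end{gather*}
Since $4(1-\eps)^3-8\eps>2$, it follows that $\|(S+A)w\|^2\geq\int\sigma^3w^2$ if $\sigma_0$ is large. Increasing $\sigma_0$, we absorb the bounded term $V-\lambda$ and obtain
\begin{equation}\label{eq-carleman}
\int e^{2\Phi}u^2\leq\int e^{2\Phi}(L_\lambda u)^2,\qquad u\in C_c^\infty(U).
\end{equation}
The number $\sigma_0$ depends only on $M$, $V$ and $I$. Put $N=\sigma_0+\alpha$.

Given $a\geq\sigma_0$, choose $h$ with $h(t)=at$ for $t\leq3$ and $h'(t)=\sigma_0$ for large $t$. This is possible by letting $\log h'$ decrease slowly. Then $e^\Phi\leq C_ae^{\sigma_0d(o,\cdot)}$. By the assumption on $v$ and interior estimates, $e^\Phi v$ and $e^\Phi\nabla v$ are in $L^2(U)$. Let $\chi$ be smooth, zero on $]-\infty,\frac12]$, and one on $[1,\infty[$. Cutting off at infinity, we may apply \eqref{eq-carleman} to $u=\chi(\varphi)v$. Since $L_\lambda u$ is supported in $\{\varphi\leq1\}$, this gives
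\[ e^{4a}\int_{2<\varphi<3}v^2\leq Ce^{2a}\|v\|_{H^1(U)}^2, \]
with $C$ independent of $a$. Letting $a\to\infty$, we see that $v$ vanishes on a non-empty open set. By unique continuation, $v=0$.
\end{proof}

\end{document}
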